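\documentclass[1p]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\sr}{\operatorname{sr}}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\begin{frontmatter}
\title{{\bf Uniqueness for the Skorokhod Problem in the Orthant:\\ An Exact Lyapunov Criterion and Its Undecidability}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension, the reflection matrices for which the Skorokhod problem in the orthant has at most one solution for each continuous input. The difference of two solutions is embedded in a linear differential inclusion with rank-one generators. Uniqueness is equivalent to nonsingularity together with the existence of a common Lyapunov norm for each irreducible block. We then prove that uniqueness is undecidable, already for rational $P$-matrices of order $124$. The criterion also enlarges the class of reflecting Brownian motions known to be pathwise unique.
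\end{abstract}
\end{frontmatter}

\section{Introduction}
The Skorokhod problem describes a path that is kept in the nonnegative orthant by pushing it, on each face, along a column of a given reflection matrix $R$. It underlies reflecting Brownian motion and the heavy traffic theory of queueing networks \cite{HR,Wil}. In optimization it is known as the dynamic complementarity problem \cite{Man,Ste}.

Existence is well understood: every input has a solution exactly when $R$ is completely-$\mathcal S$ \cite{BE}. The corresponding question for uniqueness goes back to Mandelbaum \cite{Man} and to Bernard and El Kharroubi \cite{BE}, who found that positivity of all principal minors is not enough. Write $R=I-Q$. The argument of Harrison and Reiman \cite{HR} gives uniqueness when $|Q|$ has spectral radius less than one. Dupuis and Ishii \cite{DI} gave a more general geometric condition, developed in \cite{DR,KV}, which makes the solution a Lipschitz function of the input. The planar case was completed only recently by Bass and Burdzy \cite{BB1}. They also proved pathwise uniqueness for Brownian inputs, in any dimension, when $|Q|$ has spectral radius one. To the best of our knowledge, no necessary and sufficient condition on the matrix has been published in dimension three or more.

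A similar difficulty arises for chemical reaction networks, where stability is sought for all kinetics at once. Al-Radhawi and Angeli \cite{AA} treat the unknown kinetics as nonnegative time-varying coefficients of fixed rank-one matrices. A Lyapunov function that works for all kinetics then becomes a common Lyapunov function for finitely many linear systems. A closely related approach is due to Blanchini and Giordano \cite{BG}.

Here we apply that idea with the unknown input in place of the unknown kinetics. Let $P_i$ be the projection onto the $i$th coordinate hyperplane along the $i$th column of $R$. Theorem~\ref{th.main} shows that uniqueness holds if and only if $R$ is nonsingular and no product of the $P_i$ has an eigenvalue outside the closed unit disc. Theorem~\ref{th.undec} shows that this infinite family of conditions cannot be replaced by a finite test: no algorithm decides uniqueness, even in a fixed dimension.

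Several ingredients are due to others. The reduction of uniqueness to a differential inequality is Mandelbaum's \cite{Man}; see also \cite{Ste}. Products of oblique projections are used in the Lipschitz theory of \cite{DR,KV}. We also recall an unpublished manuscript \cite{KMV} that relates dynamic complementarity to absolute stability. We were unable to consult it, and we claim no credit for that connection. Our contributions are the exact equivalence, including all marginal cases, and the undecidability theorem. Kozyakin \cite{Koz} proved that stability of desynchronized iterations has no algebraic criterion, and Blondel and Tsitsiklis \cite{BT} proved that boundedness of general matrix products is undecidable. Our matrices are much more rigid, since they are $n$ projections of corank one in $\mathbb R^n$ with independent normals and independent directions. The undecidability result of Gamarnik and Katz \cite{GK} concerns a different property, the long-time stability of a Skorokhod problem.

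Section 2 recalls the Skorokhod problem. Section 3 sets up the differential inclusion and states the criterion. Section 4 compares it with earlier results and treats reflecting Brownian motion. Undecidability is the subject of Section 5. The longer proofs are in the Appendix.

\paragraph*{Notation} The canonical basis of $\mathbb R^n$ is $e_1,\dots,e_n$, and $\one$ is a vector of ones. Inequalities, absolute values and the positive and negative parts $v^{\pm}$ are taken entrywise, and $v\gg0$ means that all entries are positive. The $i$th column of $R$ is $R_i$. For an index set $J$, the corresponding subvector is $v_J$ and the principal submatrix is $R_{JJ}$. The space of vectors supported in $J$ is $\mathbb R^J$. The spectral radius is written $\sr$. A $P$-matrix is a matrix whose principal minors are all positive. Products of matrices are finite, and the empty product is $I$.

\section{Background on the Skorokhod Problem}
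\subsection{Reflection}
Fix $R\in\mathbb R^{n\times n}$. An \emph{input} is a continuous function $f:[0,\infty)\to\mathbb R^n$ with $f(0)\ge0$. A \emph{solution} for $f$ is a pair $(x,\ell)$ of continuous functions, the \emph{state} and the \emph{regulator}, such that:
\begin{enumerate}
\item[\bf SP1.] $x(t)=f(t)+R\ell(t)\ge0$ for all $t\geq 0$;
\item[\bf SP2.] $\ell(0)=0$ and each $\ell_i$ is nondecreasing;
\item[\bf SP3.] $\int_0^\infty x_i\,d\ell_i=0$ for each $i$.
\end{enumerate}
The push on each face must point into the orthant, so the diagonal of $R$ is positive. After rescaling $\ell$, we assume throughout that $R_{ii}=1$. Thus $Q:=I-R$ has zero diagonal.

\begin{definition}[Uniqueness Property]
The matrix $R$ has the \emph{uniqueness property} if every input has at most one solution.
\end{definition}

\subsection{Existence}
The matrix $R$ is \emph{completely-$\mathcal S$} if for each nonempty $J$ there is $v\gg0$ with $R_{JJ}v\gg0$. Every $P$-matrix is completely-$\mathcal S$ \cite{CPS}. For a completely-$\mathcal S$ matrix every input has a solution. Moreover, on any interval, the oscillations of $x$ and $\ell$ are at most a constant, depending only on $R$, times the oscillation of $f$ \cite{BE}.

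\subsection{Differences of Solutions}
The input can be eliminated from the uniqueness question. We include the short proof of this observation of \cite{Man}.

\begin{lemma}\label{lem.diff}
\begin{enumerate}
\item Let $(x,\ell)$ and $(\tilde x,\tilde\ell)$ be solutions for the same input. After a change of time, $y=\ell-\tilde\ell$ is Lipschitz, and $z=x-\tilde x=Ry$ satisfies
\begin{equation}\label{e.sign}
z_i\dot y_i\le0\quad\text{a.e.},\qquad i=1,\dots,n.
\end{equation}
\item Let $y$ be locally Lipschitz with $y(0)=0$, let $z$ be continuous, and assume \eqref{e.sign}. Put $\ell(t)=\int_0^t\dot y^+$ and $\tilde\ell(t)=\int_0^t\dot y^-$. Then $(z^+,\ell)$ and $(z^-,\tilde\ell)$ are solutions for the inputs $z^+-R\ell$ and $z^--R\tilde\ell$. These inputs differ by $z-Ry$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conditions SP1--SP3 are invariant under increasing homeomorphisms of $[0,\infty)$. In the time $t+\one^T(\ell(t)+\tilde\ell(t))$ both regulators are Lipschitz. By SP3, $z_i\dot y_i=-x_i\dot{\tilde\ell}_i-\tilde x_i\dot\ell_i\le0$ almost everywhere. For the second statement, \eqref{e.sign} gives $z_i^+\dot y_i^+=z_i^-\dot y_i^-=0$, which is SP3. The remaining claims are immediate.
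\end{proof}

\section{Lyapunov Flags and Linear Differential Inclusions}
\subsection{Uncertain Systems Framework: State Coordinates}
Let $y,z$ be as in Lemma~\ref{lem.diff}-1), and let $J(t)=\{i:z_i(t)=0\}$. For $i\notin J(t)$ the number $\rho_i(t)=-\dot y_i(t)/z_i(t)$ is nonnegative. With the rank-one matrices $\Gamma^i=-R_ie_i^T$ we obtain
\begin{equation}\label{e.ldi}
\dot z=\sum_{i\notin J(t)}\rho_i(t)\,\Gamma^iz+\sum_{i\in J(t)}\dot y_i(t)\,R_i,\qquad z(0)=0.
\end{equation}
The first sum is an uncertain linear system of the kind studied in \cite{AA}. Its coefficients need not be integrable, so an instability can carry $z$ away from the origin in finite time. The second sum consists of \emph{sliding terms}, whose signs are unconstrained.

Define the projections
\[ P_i=I+\Gamma^i=I-R_ie_i^T,\qquad i=1,\dots,n. \]
Since $e^{t\Gamma^i}=e^{-t}I+(1-e^{-t})P_i$, a norm is nonincreasing along $\dot z=\Gamma^iz$ if and only if $P_i$ does not increase it; compare \cite{BG}. Reducible matrices require one norm for each layer of a triangular decomposition.

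\begin{definition}[Lyapunov Flag]\label{def.flag}
Consider subspaces $\{0\}=V_0\subset V_1\subset\dots\subset V_m=\mathbb R^n$, and seminorms $N_j$ on $V_j$ with kernel $V_{j-1}$. A matrix $M$ is \emph{nonexpansive} if $MV_j\subset V_j$ and $N_j(Mv)\le N_j(v)$ for all $j\geq1$ and $v\in V_j$. These data form a \emph{Lyapunov flag} for $R$ if $P_1,\dots,P_n$ are nonexpansive.
\end{definition}

We can now state the criterion, which is proved in the Appendix.

\begin{theorem}[Characterization of Uniqueness]\label{th.main}
The following are equivalent:
\begin{enumerate}
\item $R$ has the uniqueness property.
\item Every $C^\infty$ input has at most one solution.
\item $\det R\ne0$, and every product of $P_1,\dots,P_n$ has spectral radius at most one.
\item $\det R\neq0$, and $R$ admits a Lyapunov flag.
\end{enumerate}
If they hold, then $R$ is a $P$-matrix.
\end{theorem}

\begin{remark}
When $\det R\ne0$, the proof shows that each $V_j$ is a coordinate subspace. Condition 4 then says that the systems $\dot z=\Gamma^iz$ attached to each irreducible diagonal block of $R$ have a common Lyapunov norm. No strict decrease is required, and no separate condition is needed for the sliding terms.
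\end{remark}

\begin{corollary}[Well-Posedness]
Under the conditions of Theorem~\ref{th.main}, every input has exactly one solution. The solution depends continuously on the input, for uniform convergence on compact intervals.
\end{corollary}
\begin{proof}
Since $R$ is a $P$-matrix, the results of Section 2.2 apply. If a sequence of inputs converges, the oscillation bound makes the sequence of solutions relatively compact. Every limit point satisfies SP1--SP3 for the limiting input, so there is only one.
\end{proof}

\subsection{Dual Framework: Regulator Coordinates}
Let $U_i=I-e_ie_i^TR$, so that $RU_i=P_iR$. The matrix $U_i$ changes a single coordinate:
\begin{equation}\label{e.update}
y_i\leftarrow(Qy)_i.
\end{equation}
For nonsingular $R$, Theorem~\ref{th.main} can therefore be applied to the $U_i$ in place of the $P_i$. It becomes a statement about Gauss--Seidel updates performed in an arbitrary order.

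\begin{corollary}[Symmetries]
If $R$ has the uniqueness property, then so do $R^T$ and $DRD^{-1}$, for every nonsingular diagonal matrix $D$.
\end{corollary}
\begin{proof}
The projections associated with these matrices are $U_i^T$ and $DP_iD^{-1}$, respectively. Hence condition 3 is preserved.
\end{proof}

\section{Application to Classes of Reflection Matrices}
\subsection{Relationship to Previous Results}
For $n=2$, the nonzero eigenvalues of products of $P_1,P_2$ are powers of $R_{12}R_{21}$, which is itself an eigenvalue of $P_1P_2$. Uniqueness therefore holds exactly when $-1\le R_{12}R_{21}<1$. This recovers the planar classification completed in \cite{BB1}. The critical case of the Harrison--Reiman condition can now be settled in every dimension.

\begin{corollary}[Critical Case]\label{cor.crit}
If $\sr(|Q|)\le1$, then all products of the $P_i$ have spectral radius at most one. In this case $R$ has the uniqueness property if and only if $\det R\ne0$.
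\end{corollary}
\begin{proof}
If $\sr(|Q|)<1$, then $R$ is nonsingular, and $w=(I-|Q|)^{-1}\one\gg0$ satisfies $|Q|w\le w$. The updates \eqref{e.update} do not increase $\max_i|y_i|/w_i$, which gives the spectral bound. If $\sr(|Q|)=1$, apply this to $\theta Q$ and let $\theta\uparrow1$ in each product.
\end{proof}

\subsection{A Piecewise Linear Lyapunov Function}
The criterion goes beyond the earlier sufficient conditions already for $n=3$. Let
\[ R=\begin{bmatrix}1&1&-1/2\\-1&1&1/2\\-1&0&1\end{bmatrix},\qquad \det R=1. \]
Use the coordinates $(\alpha,\beta,\gamma)=(y_1-y_3/2,\;y_2,\;y_3/2)$. Then $U_1$ replaces $\alpha$ by $-\beta$, $U_2$ replaces $\beta$ by $\alpha$, and $U_3$ replaces both $\alpha$ and $\gamma$ by their mean. Thus $\max\{|\alpha|,|\beta|,|\gamma|\}$ is a common Lyapunov norm, and $R$ has the uniqueness property.

Here $\sr(|Q|)>1$, because $|Q|$ is irreducible and has a proper principal submatrix of spectral radius one. The solution map is also not Lipschitz, so the criterion of \cite{DI} fails. To see this, let $|\theta|\le1$. First move $z-Ry$ linearly to $-\theta e_i$ with $y$ fixed. Then, keeping $z-Ry$ fixed, move $y_i$ until $z_i=0$. This respects \eqref{e.sign} and performs the update $y_i\leftarrow(Qy)_i+\theta$. Alternating $i=1,2$ with suitable signs $\theta=\pm1$ makes $y$ arbitrarily large. By Lemma~\ref{lem.diff}-2), inputs at distance at most one can have states arbitrarily far apart.

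\subsection{Reflecting Brownian Motion}
Let $f$ be a Brownian motion with respect to some filtration, with constant drift, nondegenerate covariance and $f(0)\geq0$. An adapted pair satisfying SP1--SP3 is a \emph{semimartingale reflecting Brownian motion} (SRBM). Reiman and Williams \cite{RW} proved that every SRBM satisfies
\begin{equation}\label{e.rw}
\int_0^\infty 1_{\{x_i=x_j=0\}}\,d\ell_j=0\quad\text{a.s.},\qquad i\ne j.
\end{equation}
This removes the sliding terms, and with them the need for nonsingularity.

\begin{theorem}[Pathwise Uniqueness]\label{th.srbm}
Assume that all products of the $P_i$ have spectral radius at most one. Then two SRBMs on the same filtered probability space, with the same $R$ and the same $f$, coincide almost surely.
\end{theorem}

\begin{remark}
By Corollary~\ref{cor.crit} this contains the Brownian result of \cite{BB1}, and the example above shows that the extension is strict. Pathwise uniqueness does fail for some matrices \cite{BB2}. We do not claim that the hypothesis is necessary for Brownian inputs.
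\end{remark}

\section{Undecidability of Uniqueness}
Existence of solutions can be tested by finitely many linear programs. Uniqueness is different.

\begin{theorem}[Undecidability]\label{th.undec}
Fix $n\ge124$. No algorithm decides whether a given rational $n\times n$ $P$-matrix with unit diagonal has the uniqueness property.
\end{theorem}

The proof, given in the Appendix, regards the coordinates of $y$ as memory cells that an adversary updates by \eqref{e.update}. Two cells form a marginally stable oscillator. The others evaluate words of an instance of the Post correspondence problem, and feed a small signal back to the oscillator. Any order of updates that corrupts this computation is paid for by a loss of amplitude. As a result, the amplitude can grow without bound exactly when the instance has a solution.

\begin{corollary}[Absence of Finite Certificates]
For $n\ge124$, the set of rational $n\times n$ matrices with the uniqueness property is not recursively enumerable. In particular, some of them admit no Lyapunov flag with piecewise linear seminorms.
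\end{corollary}
\begin{proof}
The complement is recursively enumerable by condition 3 of Theorem~\ref{th.main}. The first claim therefore follows from Theorem~\ref{th.undec}. For a given number of linear pieces, the existence of a Lyapunov flag is a first-order statement over the reals, so it is decidable by Tarski's theorem. Hence the nonsingular rational matrices with a piecewise linear flag form a recursively enumerable set.
\end{proof}

\section{Conclusions}
Treating the input as an uncertainty turns uniqueness for the Skorokhod problem in the orthant into a common Lyapunov function problem with rank-one generators. This gives an exact criterion in every dimension, and shows that no effective criterion exists from dimension $124$ on. We have not determined the least dimension in which the problem is undecidable, or the exact range of pathwise uniqueness for Brownian inputs.

\section*{Appendix: Proofs}
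Three lemmas are needed for Theorems~\ref{th.main} and~\ref{th.srbm}. The first is classical in the theory of matrix semigroups \cite{BW}, and we recall a standard trace argument for it. Note that, for a fixed flag, products and convex combinations of nonexpansive matrices are nonexpansive. A nonexpansive matrix has spectral radius at most one, because it has norm at most one on each quotient $V_j/V_{j-1}$.

\begin{lemma}\label{lem.flag}
The matrix $R$ admits a Lyapunov flag if and only if all products of the $P_i$ have spectral radius at most one.
\end{lemma}
\begin{proof}
Only the construction of the flag remains to be done. Take a maximal chain of subspaces invariant under all $P_i$, and fix one quotient. Let $\mathcal A$ be the algebra spanned by the maps that the products induce on it. This algebra contains the identity and acts irreducibly.

Suppose that $A\in\mathcal A$ satisfies $\operatorname{tr}(BA)=0$ for all $B\in\mathcal A$. Then all positive powers of each $BA$ have zero trace, so $BA$ is nilpotent. If $Av\ne0$ for some $v$, irreducibility provides $B$ with $BAv=v$, a contradiction. Hence $A=0$.

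It follows that $A\mapsto\max_k|\operatorname{tr}(B_kA)|$ is a norm on $\mathcal A$, where $\{B_k\}$ is a basis consisting of products. Every product has norm at most $n$, by the spectral hypothesis. So the products are bounded on the quotient. Starting from any norm on the quotient, the supremum of $\|Mv\|$ over all products $M$ is a norm that no $P_i$ increases. Pull it back to $V_j$ to obtain $N_j$.
\end{proof}

\begin{lemma}\label{lem.slide}
Assume that $\det R\neq0$ and fix a Lyapunov flag. Then $R$ is a $P$-matrix. For every $J$, the projection $P_J$ onto $\{v:v_J=0\}$ along $\operatorname{span}\{R_i:i\in J\}$ is well defined and nonexpansive.
\end{lemma}
\begin{proof}
Let $V$ be invariant under all $P_i$, and let $L$ be the set of coordinates that do not vanish identically on $V$. Since $v-P_iv=v_iR_i$, we have $\operatorname{span}\{R_i:i\in L\}\subset V\subset\mathbb R^L$. The columns of $R$ are independent, so both inclusions are equalities. Thus the flag puts $R$ in block triangular form. If $K$ indexes a diagonal block, the corresponding quotient is $\mathbb R^K$. On it the $P_i$ with $i\in K$ act as the projections associated with the nonsingular matrix $R_{KK}$.

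For nonempty $J$, the matrix $M=|J|^{-1}\sum_{i\in J}P_i$ is nonexpansive. Suppose that $J\subset K$ and that $R_{JJ}v=0$ for some nonzero $v\in\mathbb R^J$. Then $w=R_{KK}v$ is nonzero and $w_J=0$. On the quotient we get $M^kv=v-kw/|J|$, which is unbounded. This is impossible, so $R_{JJ}$ is nonsingular. By block triangularity, the same holds for every $J$.

Consequently the two subspaces in the statement are complementary. On the first, $M$ is the identity. On the second, it has matrix $I-R_{JJ}/|J|$ in the basis $\{R_i\}_{i\in J}$. Since $\sr(M)\le1$, the nonsingular matrix $R_{JJ}$ has no negative eigenvalue. Its determinant is therefore positive.

Let $\varphi$ be the characteristic polynomial of $I-R_{JJ}/|J|$, normalized by $\varphi(1)=1$. Then $P_J=\varphi(M)$, so $P_J$ preserves the flag. Write $1-\varphi(\lambda)=(\lambda-1)\psi(\lambda)$. For $v\in V_j$ and $u=\psi(M)v\in V_j$,
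\[ P_Jv=\frac1k\sum_{i=0}^{k-1}M^iv-\frac{M^ku-u}{k}. \]
Hence $N_j(P_Jv)\le N_j(v)+2N_j(u)/k$. Let $k\to\infty$. Finally, $P_\emptyset=I$.
\end{proof}

\begin{lemma}\label{lem.zero}
Fix a Lyapunov flag, and let $z$ be Lipschitz with $z(0)=0$. Suppose that at almost every time there are a nonexpansive matrix $S$ and numbers $\rho_i\ge0$ with $Sz=z$ and $\dot z=S\sum_i\rho_i\Gamma^iz$. Then $z\equiv0$.
\end{lemma}
\begin{proof}
Suppose that $z$ takes its values in $V_j$, which is true for $j=m$. At almost every time,
\[ z+h\dot z=S\Big[\Big(1-h\sum_i\rho_i\Big)I+h\sum_i\rho_iP_i\Big]z. \]
For small $h>0$ the bracket is a convex combination of nonexpansive matrices. So $N_j(z+h\dot z)\le N_j(z)$, and the Lipschitz function $N_j(z(t))$ has nonpositive derivative almost everywhere. It starts at zero, so it vanishes identically and $z$ takes its values in $V_{j-1}$. Descending induction on $j$ finishes the proof.
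\end{proof}

\paragraph*{Proof of Theorem~\ref{th.main}}
The implication $1\Rightarrow2$ is trivial, and $3\Leftrightarrow4$ is Lemma~\ref{lem.flag}. The $P$-matrix property is part of Lemma~\ref{lem.slide}.

\emph{$4\Rightarrow1$.} Consider \eqref{e.ldi}. A Lipschitz function has zero derivative almost everywhere on its zero set. So, with $J=J(t)$, both $z_J$ and $\dot z_J$ vanish for almost every $t$. The projection $P_J$ fixes $z$ and $\dot z$ and annihilates the sliding terms. Therefore
\[ \dot z=P_J\sum_{i\notin J}\rho_i\Gamma^iz. \]
Lemmas~\ref{lem.slide} and~\ref{lem.zero} give $z\equiv0$, and then $y=R^{-1}z\equiv0$.

\emph{$2\Rightarrow3$.} If $Rv=0$ with $v\ne0$, apply Lemma~\ref{lem.diff}-2) to $y(t)=tv$ and $z=0$. This gives two solutions for one linear input.

Suppose next that a product $M$ has an eigenvalue $\lambda$ with $|\lambda|>1$. Choose an eigenvector $v$ with $\operatorname{Re}v\ne0$, and put $v^k=\operatorname{Re}(\lambda^{-k}v)$. Then $Mv^{k+1}=v^k$. From any point $w$, the variable $z$ can travel along the segment from $w$ to $P_iw$ while $y_i$ changes by $-w_i$. This respects \eqref{e.sign} and keeps $z-Ry$ constant. Following the factors of $M$, we join $v^{k+1}$ to $v^k$ by a fixed number of such segments, of lengths $O(|\lambda|^{-k})$.

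Cut each segment into $n+1$ possibly degenerate pieces, on which no coordinate of $z$ changes sign. Number all the pieces $k=1,2,\dots$ backwards from $v^0$. The displacement of $(y,z)$ on piece $k$ is $O(\theta^k)$ for some $\theta<1$. Traverse that piece during $[1/(k+1),1/k]$, using a rescaled copy of one nondecreasing $C^\infty$ function whose derivatives all vanish at both ends. Start from $y(0)=z(0)=0$, and keep both functions constant for $t\ge1$. Then $z=Ry$, \eqref{e.sign} holds, and $z(1)=v^0\neq0$.

Lemma~\ref{lem.diff}-2) gives two solutions with different states for the input $f=z^+-R\ell$. On each piece, $f$ is an affine function of the position along that piece. Its $j$th derivative on piece $k$ is thus $O(\theta^kk^{2j})$, which tends to zero as $k\to\infty$. Hence $f$ is $C^\infty$ on $[0,\infty)$. \hfill$\blacksquare$

\paragraph*{Proof of Theorem~\ref{th.srbm}}
Fix a sample path on which both solutions satisfy \eqref{e.rw}, and change time as in Lemma~\ref{lem.diff}. We claim that $\dot y_i=0$ almost everywhere on $\{z_i=0\}$. Where $x_i=\tilde x_i>0$, this follows from SP3. Where $x_i=\tilde x_i=0$, SP3 and \eqref{e.rw} give $\dot y_j=0$ almost everywhere for all $j\ne i$. There we have $\dot y_i=\dot z_i=0$ almost everywhere.

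So \eqref{e.ldi} has no sliding terms. Lemmas~\ref{lem.flag} and~\ref{lem.zero}, with $S=I$, give $z\equiv0$. The claim then gives $y\equiv0$. \hfill$\blacksquare$

\paragraph*{Proof of Theorem~\ref{th.undec}}
Adjoining an identity block changes neither the $P$-matrix property nor the uniqueness property. So it suffices to treat $n=124$.

We use Neary's theorem \cite{Nea} that the Post correspondence problem with five pairs is undecidable. That is, given words $u_1,v_1,\dots,u_5,v_5$ over two symbols, no algorithm decides whether $u_{a_1}\cdots u_{a_j}=v_{a_1}\cdots v_{a_j}$ for some nonempty sequence of indices. We first put this problem in matrix form, by an encoding in the style of \cite{Pat}. For $X\in\mathbb R^{10}$, write $\bar X$ for the mean of its entries and $\Pi X=X-\bar X\one$.

\begin{lemma}\label{lem.pcp}
From an instance one can compute $A_1,\dots,A_7\in\mathbb Q^{10\times10}$ and $b,c\in\mathbb Q^{10}$, with entries in $[-1,1]$, such that $A_a\one=A_a^T\one=0$, $\one^Tb=\one^Tc=0$, and the following hold.
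\begin{enumerate}
\item If the instance has no solution, then $c^TA_{a_m}\cdots A_{a_1}b\le0$ for every sequence $a_1,\dots,a_m$.
\item If it has a solution, then $c^TA_{a_m}\cdots A_{a_1}b>0$ for some sequence such that $A_{a_j}b=0$ for $j>1$ and $c^TA_{a_j}=0$ for $j<m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Read words over $\{1,2\}$ as integers in base three; this reading is injective. Appending $(u_a,v_a)$ changes the pair of values $(\alpha,\beta)$ affinely. So it acts linearly on $(1,\alpha,\beta,\alpha^2,\alpha\beta,\beta^2)$. Add to these six coordinates a flag $\iota$, a start coordinate $\sigma$ and an output coordinate $o$.

For $a\le5$, let $A_a$ perform this linear action and copy the first of the six coordinates into $\iota$. Let $A_6$ copy $\sigma$ into the first coordinate. Let $A_7$ write into $o$ the linear form that represents $\iota-(\alpha-\beta)^2$. Each matrix sets all other coordinates to zero. Let $b$ and $c$ be the unit vectors of $\sigma$ and $o$.

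Then $c^TA_{a_m}\cdots A_{a_1}b=0$ unless $a_1=6$, $a_m=7$ and all other indices are at most $5$. In that case the value is $\iota-(\alpha-\beta)^2$. It is positive exactly when the middle indices form a nonempty solution. Also $A_ab=0$ for $a\neq6$, and $c^TA_a=0$ for $a\ne7$.

Finally, let $E:\mathbb R^9\to\mathbb R^{10}$ send $v$ to $(v,-\one^Tv)$, and let $F$ consist of the first nine rows of $\Pi$. Then $FE=I$, $F\one=0$ and $\one^TE=0$. Replace $A_a,b,c^T$ by small positive rational multiples of $EA_aF,Eb,c^TF$.
\end{proof}

\emph{Step 1: The matrix.}
Call the coordinates of $y$ \emph{cells} and the indices $a=1,\dots,7$ \emph{letters}. There are $24$ scalar cells
\[ s,\ r,\quad h_1,\dots,h_6,\quad \omega_1,\omega_2,\quad g_1,\dots,g_7,\quad d_1,\dots,d_7, \]
and ten \emph{registers} $W,X,Y,B_1,\dots,B_7$ of ten cells each. All cells other than $s$ and $r$ are \emph{auxiliary}.

Put $\kappa=10^{-4}$, and let $\delta>0$ be a sufficiently small rational number. Throughout, $C$ and the constants in $O(\cdot)$ are independent of $\delta$, of the instance and of the order of updates. Hence one fixed $\delta$ serves for all instances, and the construction is computable.

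Write $h_0=s$ and $\xi_p=(h_{p-1}-h_p)/2$ for $p=1,\dots,6$. The rows of $Q$ are defined by the updates \eqref{e.update} as follows:
\begin{align*}
s&\leftarrow-r,\qquad r\leftarrow s+\delta^2\Phi,\qquad h_p\leftarrow h_{p-1},\qquad g_a\leftarrow s,\\
d_a&\leftarrow\xi_3-\kappa g_a,\qquad \omega_1\leftarrow\tfrac12(\xi_3-\bar X),\qquad \omega_2\leftarrow\tfrac12(\xi_5-\bar Y),\\
W&\leftarrow\xi_1\one-\delta\,\Pi X,\\
X&\leftarrow\xi_4\one+\delta\,(sb-\Pi Y),\\
B_a&\leftarrow\big(\xi_2+\xi_3+\xi_4+\xi_5+\kappa(g_a-2\xi_3-2\xi_4-\xi_5)\big)\one+\delta A_a(\delta X+W),\\
Y&\leftarrow\xi_6\one+\delta\,\Pi\textstyle\sum_aB_a.
\end{align*}
Here the \emph{score} $\Phi$ is the linear form
\begin{align*}
\Phi={}&\sum_{p=1}^6(h_p-s)+\sum_{a=1}^7(g_a-s)+(\bar W+\bar X+\bar Y+\omega_1+\omega_2-5s)\\
&+\sum_{a=1}^7\big(2\bar B_a+d_a-(3+\kappa)s\big)+\delta\,c^TY.
\end{align*}
The rule for a register stands for ten separate updates, which may occur at different times. No cell reads itself, so $Q$ has zero diagonal.

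At $\delta=0$, the matrix $R=I-Q$ is block triangular after a permutation. Its diagonal blocks are $\left[\begin{smallmatrix}1&1\\-1&1\end{smallmatrix}\right]$ and scalars equal to $1$. All its principal minors are $1$ or $2$. Therefore $R$ is a $P$-matrix for small $\delta$. We will show that it has the uniqueness property exactly when the instance has no solution.

\medskip
\emph{Step 2: Cycles.}
Only $s$ reads $r$, and $s$ reads nothing else. Given a sequence of updates, consider its subsequence of $r$- and $s$-updates. Keep only the last of each run of $r$-updates and the first of each run of $s$-updates. This does not change the product. The sequence then consists of an initial part with no update of $s$, a number of \emph{cycles}, and a final incomplete cycle. Each cycle consists of auxiliary updates and one update of $s$, in any order, followed by one update of $r$.

It is convenient to multiply the whole vector $y$ by $-1$ after each cycle, which affects no norm. Values at the \emph{end} of a cycle are taken before this sign change. Let $s_t$ and $\Phi_t$ be the values of $s$ and $\Phi$ at the end of cycle $t$. During cycle $t$ the cell $s$ switches once, from $-s_{t-1}$ to $s_t$, and
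\begin{equation}\label{e.amp}
s_{t+1}=s_t+\delta^2\Phi_t.
\end{equation}

Call cycle $t$ \emph{synchronous} if $s_{t-1},s_t>0$, every auxiliary cell is updated in it, and all $h_p$ and $g_a$ start at $-s_{t-1}$ and end at $s_t$. In such a cycle each $g_a$ switches exactly once, from its \emph{old} value to its \emph{new} value. The cells $h_0,\dots,h_6$ also switch once each, in this order. For $p=0,\dots,7$, let \emph{phase $p$} be the part of the cycle in which exactly $p$ of these seven cells have switched. Put $\mu_t=(s_t+s_{t-1})/2$. Then
\[ \xi_p=\mu_t\ \text{ in phase }p,\qquad \xi_p=0\ \text{ in all other phases}. \]

A synchronous cycle is \emph{perfect} if the following hold.
\begin{enumerate}
\item[\bf C1.] The last updates of the cells of $W$, $X$ and $Y$ lie in phases $1$, $4$ and $6$, respectively.
\item[\bf C2.] The last update of $\omega_1$ lies in phase $3$ and precedes every update of $X$ in the cycle. The last update of $\omega_2$ lies in phase $5$ and precedes every update of $Y$ in the cycle.
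\item[\bf C3.] For each letter $a$, the last update of $d_a$ lies in phase $3$, and the last updates of all cells of $B_a$ read the new $g_a$. Moreover, either those updates of $B_a$ all lie in phase $2$ (the letter is \emph{off}), or they all lie in phase $5$ and the last update of $d_a$ reads the old $g_a$ (the letter is \emph{on}).
\end{enumerate}
Any set of letters can be turned on, by using the order
\begin{gather*}
s;\ \ W;\ \ h_1;\ \ (g_a,B_a)_{a\text{ off}};\ \ h_2;\ \ (d_a)_{a},\omega_1;\ \ h_3;\ \ X;\\
h_4;\ \ (g_a,B_a)_{a\text{ on}},\omega_2;\ \ h_5;\ \ Y;\ \ h_6;\ \ r.
\end{gather*}

\medskip
\emph{Step 3: The effect of a perfect cycle.}
Let $\hat X_t$ and $\hat Y_t$ be the values of $\Pi X$ and $\Pi Y$ at the end of cycle $t$. Suppose that cycle $t$ is perfect. By C2, $\Pi X=-\hat X_{t-1}$ throughout phases $0$ to $2$, and $\Pi Y=-\hat Y_{t-1}$ throughout phases $0$ to $4$. By C1, $\Pi W=\delta\hat X_{t-1}$ from phase $2$ on, and $X$ has its final value from phase $5$ on. Hence the final value of $\Pi B_a$ is zero if $a$ is off, and is $\delta^2A_a(\hat X_t+\hat X_{t-1})$ if $a$ is on. It follows that
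\begin{equation}\label{e.data}
\hat X_t=\delta\,(s_tb+\hat Y_{t-1}),\qquad \hat Y_t=\delta^3\sum_{a\text{ on}}A_a(\hat X_t+\hat X_{t-1}).
\end{equation}

At the end of the cycle we have $\bar W=\bar X=\bar Y=\mu_t$, and
\[ (\bar B_a,d_a)=\begin{cases}(\mu_t+\kappa s_t,\ \mu_t-\kappa s_t)&\text{if $a$ is off},\\ (\mu_t+\kappa(s_t-\mu_t),\ \mu_t+\kappa s_{t-1})&\text{if $a$ is on}.\end{cases} \]
In both cases $2\bar B_a+d_a=3\mu_t+\kappa s_t$. If cycle $t-1$ is also perfect, then $\omega_1=\omega_2=(\mu_t+\mu_{t-1})/2$. In that case $\Phi_t=\delta c^T\hat Y_t+25(\mu_t-s_t)+(\mu_{t-1}-s_t)$, that is,
\begin{equation}\label{e.score}
\Phi_t=\delta\,c^T\hat Y_t-\tfrac{27}2(s_t-s_{t-1})-\tfrac12(s_{t-1}-s_{t-2}).
\end{equation}

\medskip
\emph{Step 4: If the instance has a solution, uniqueness fails.}
Let $y^*$ be the vector with $s=r=h_p=g_a=\omega_1=\omega_2=1$ and
\[ d_a=1-\kappa,\quad B_a=(1+\kappa)\one,\quad W=\one+\delta^2b,\quad X=\one+\delta b,\quad Y=\one. \]
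A perfect cycle with all letters off carries $-y^*$ to $y^*$. So we may regard $y^*$ as the end of each cycle $t\leq0$, with $s_t=1$ and $\Phi_t=0$.

Take $a_1,\dots,a_m$ from Lemma~\ref{lem.pcp}-2), and run perfect cycles. In cycle $2j-1$ turn on only the letter $a_j$, for $j=1,\dots,m$. In all other cycles turn every letter off. By \eqref{e.amp}--\eqref{e.score} and induction, $\Phi_t=0$ for $t<2m-1$, and
\[ \hat Y_{2j-1}=2\delta^{4j}A_{a_j}\cdots A_{a_1}b,\qquad j=1,\dots,m. \]
Thus $\gamma:=\Phi_{2m-1}$ is positive and $O(\delta)$. For $t\ge2m$ we have $\hat Y_t=0$, and so
\[ \Phi_t=-\delta^2\big(\tfrac{27}2\Phi_{t-1}+\tfrac12\Phi_{t-2}\big). \]
Hence $\Phi_t$ decays geometrically, $s_t$ stays positive, and $\sum_t\Phi_t=\gamma/(1+14\delta^2)>0$. Therefore $s_t\to s_\infty>1$. By the formulas of Step 3, the vector at the end of cycle $t$ converges to $s_\infty y^*$.

Suppose that $R$ had a Lyapunov flag, and let $j$ be the least index with $Ry^*\in V_j$. Since $RU_i=P_iR$, the updates keep $Ry$ in $V_j$ and do not increase $N_j(Ry)$. We would get $s_\infty N_j(Ry^*)\le N_j(Ry^*)$ with $N_j(Ry^*)>0$, a contradiction. By Theorem~\ref{th.main}, uniqueness fails.

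\medskip
\emph{Step 5: If the instance has no solution, uniqueness holds.}
By Theorem~\ref{th.main} it suffices to show that the products of the $U_i$ are bounded. Start with $\|y\|_\infty\le1$. As long as $|s|\le1+\delta$, induction on the updates gives these bounds on absolute values:
\begin{equation}\label{e.box}
\begin{array}{ll}
1+\delta&\text{for }h_p\text{ and }g_a,\\
1+C\delta&\text{for }\omega_1,\omega_2\text{ and the cells of }W,X,Y,\\
1+4\kappa+C\delta\quad&\text{for }d_a\text{ and the cells of }B_a.
\end{array}
\end{equation}
Indeed, a sum of consecutive $\xi_p$ telescopes, so its absolute value is at most $1+\delta$. All terms that carry a factor $\delta$ are $O(\delta)$ while the auxiliary cells stay in $[-2,2]$. In particular $|\Phi|\le C$.

The initial part of a sequence therefore has norm at most $2$. It remains to prove that $|s_t|\le1+\delta$ for all $t$ when cycle $1$ starts from $\|y\|_\infty\le1$. Suppose not, and let $T+1$ be the first index at which this fails. By symmetry we may assume $s_{T+1}>1+\delta$. Let $t_0\le T$ be the last index with $s_{t_0}\le1$, and put $\mathcal T=\{t_0+1,\dots,T\}$. Then $1<s_t\le1+\delta$ on $\mathcal T$. We claim that
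\begin{equation}\label{e.total}
\sum_{t\in\mathcal T}\Phi_t\le1.
\end{equation}
By \eqref{e.amp} this gives $s_{T+1}\le1+C\delta^2<1+\delta$, the desired contradiction.

Say that a cycle \emph{fails} if some auxiliary cell is nonpositive at its end. Call $t$ \emph{regular} if the cycles $t-2,t-1,t$ belong to $\mathcal T$ and none of them fails. We split the sum in \eqref{e.total} into three parts.

\smallskip
\emph{(a) Irregular cycles.} Apart from the terms $-7\kappa s$ and $\delta c^TY$, the score is a weighted sum of the differences between the auxiliary cells and $s$. Each weight is at least $1/10$, and the weights add up to $39$. By \eqref{e.box}, $\Phi_t\le156\kappa+C\delta$ on $\mathcal T$, and this bound improves by $1/10$ if cycle $t$ fails. If $\mathcal T$ contains $n_1$ irregular cycles, then at least $(n_1-2)/3$ of them fail. Their total score is at most
\[ (156\kappa+C\delta)\,n_1-\frac{n_1-2}{30}\le1-\frac{n_1}{100}. \]

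\emph{(b) Regular cycles that are not perfect.} Let $t$ be regular. Cycles $t-1$ and $t$ both start with $s$ and all auxiliary cells negative, and end with them positive. The cells $h_p,g_a$ only copy values, so the only positive value they can acquire is the new value of $s$. Hence they end these two cycles at $s_{t-1}$ and $s_t$, respectively. Every auxiliary cell changes sign in cycle $t$, so it is updated. Thus cycle $t$ is synchronous, and the first two sums in $\Phi_t$ vanish. We examine the other terms, with all values understood up to $O(\delta)$.

A cell of $W$, $X$ or $Y$ ends at $1$ if its last update obeys C1, and at $0$ otherwise.

We always have $\omega_1\le1$. If its last update is outside phase $3$, then $\omega_1\le1/2$. If that update is in phase $3$ but follows an update of a cell of $X$, then this cell holds $0$ at that moment, and $\omega_1\le19/20$. The same argument applies to $\omega_2$, phase $5$ and $Y$.

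For a letter $a$, the final values are determined by the last updates:
\begin{align*}
\text{a cell of }B_a&:\ \begin{cases}1+\kappa&\text{phase 2, new }g_a,\\ 1&\text{phase 5, new }g_a,\\ \le1-\kappa&\text{otherwise},\end{cases}
&
d_a&:\ \begin{cases}1+\kappa&\text{phase 3, old }g_a,\\ 1-\kappa&\text{phase 3, new }g_a,\\ \le\kappa&\text{otherwise}.\end{cases}
\end{align*}
If $d_a=1+\kappa$, then $g_a$ was old throughout phase $2$, so all cells of $B_a$ are at most $1$. Otherwise $d_a\le1-\kappa$, and all cells of $B_a$ are at most $1+\kappa$. In either case $2\bar B_a+d_a\le3+\kappa$. If C3 is violated for $a$, the deficit is at least $\kappa/5$.

Altogether, $\Phi_t\le C\delta$ for every regular cycle. If the cycle is not perfect, then $\Phi_t\le-\kappa/5+C\delta\le-\kappa/10$. Let $n_2$ be the number of regular cycles that are not perfect.

\smallskip
\emph{(c) Regular perfect cycles.} Consider a maximal run $t_1,\dots,t_2$ of such cycles. Regard the numbers $s_t$ and the choices of letters as given. Split the solution of \eqref{e.data} into the solution with zero data at time $t_1-1$ and a solution of the homogeneous recursion.

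Since $s_t>0$, the first part consists of nonnegative combinations of vectors $A_{a_j}\cdots A_{a_1}b$. By Lemma~\ref{lem.pcp}-1), its contribution to $c^T\hat Y_t$ is nonpositive. The second part starts with norm at most $C$, and its norm is at least halved in each cycle. So $c^T\hat Y_t\le C2^{-(t-t_1)}$.

For $t_1<t\leq t_2$ we may use \eqref{e.score}. The sum of its last two terms telescopes to $O(\delta)$, because $1<s_t\le1+\delta$ on $\mathcal T$. Also $\Phi_{t_1}\le C\delta$ by (b). The total score of the run is therefore at most $C\delta$.

\smallskip
Each run in (c) is immediately preceded by a cycle counted in (a) or (b). Hence, for small $\delta$,
\[ \sum_{t\in\mathcal T}\Phi_t\le1-\frac{n_1}{100}-\frac{\kappa\,n_2}{10}+C\delta\,(n_1+n_2)\le1. \]
This proves \eqref{e.total} and completes Step 5.

By Steps 4 and 5, an algorithm for the uniqueness property would decide the Post correspondence problem with five pairs. \hfill$\blacksquare$

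\begin{thebibliography}{99}
\bibitem{AA} M. Ali Al-Radhawi, D. Angeli, Robust Lyapunov functions for reaction networks: an uncertain system framework, arXiv:1509.02086, 2015.
\bibitem{BB1} R. F. Bass, K. Burdzy, Uniqueness for the Skorokhod problem in an orthant: critical cases, arXiv preprint, 2024.
\bibitem{BB2} R. F. Bass, K. Burdzy, Pathwise non-uniqueness for Brownian motion in a quadrant with oblique reflection, arXiv preprint, 2024.
\bibitem{BW} M. A. Berger, Y. Wang, Bounded semigroups of matrices, Linear Algebra Appl. 166 (1992) 21--27.
\bibitem{BE} A. Bernard, A. El Kharroubi, R\'egulations d\'eterministes et stochastiques dans le premier ``orthant'' de $\mathbb R^n$, Stochastics Stochastics Rep. 34 (1991) 149--167.
\bibitem{BG} F. Blanchini, G. Giordano, Piecewise-linear Lyapunov functions for structural stability of biochemical networks, Automatica 50 (2014) 2482--2493.
\bibitem{BT} V. D. Blondel, J. N. Tsitsiklis, The boundedness of all products of a pair of matrices is undecidable, Systems Control Lett. 41 (2000) 135--140.
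\bibitem{CPS} R. W. Cottle, J.-S. Pang, R. E. Stone, The Linear Complementarity Problem, Academic Press, 1992.
\bibitem{DI} P. Dupuis, H. Ishii, On Lipschitz continuity of the solution mapping to the Skorokhod problem, with applications, Stochastics Stochastics Rep. 35 (1991) 31--62.
\bibitem{DR} P. Dupuis, K. Ramanan, Convex duality and the Skorokhod problem I, II, Probab. Theory Related Fields 115 (1999) 153--195, 197--236.
\bibitem{GK} D. Gamarnik, D. Katz, The stability of the deterministic Skorokhod problem is undecidable, Queueing Syst. 79 (2015) 221--249.
\bibitem{HR} J. M. Harrison, M. I. Reiman, Reflected Brownian motion on an orthant, Ann. Probab. 9 (1981) 302--308.
\bibitem{Koz} V. S. Kozyakin, Algebraic unsolvability of problem of absolute stability of desynchronized systems, Autom. Remote Control 51 (1990) 754--759.
\bibitem{KMV} V. Kozyakin, A. Mandelbaum, A. Vladimirov, Absolute stability and dynamic complementarity, unpublished manuscript (cited from memory).
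\bibitem{KV} P. Krej\v c\'\i, A. Vladimirov, Lipschitz continuity of polyhedral Skorokhod maps, Z. Anal. Anwendungen 20 (2001) 817--844.
\bibitem{Man} A. Mandelbaum, The dynamic complementarity problem, unpublished manuscript, 1989.
\bibitem{Nea} T. Neary, Undecidability in binary tag systems and the Post correspondence problem for five pairs of words, in: STACS 2015, LIPIcs 30, pp. 649--661.
\bibitem{Pat} M. S. Paterson, Unsolvability in $3\times3$ matrices, Stud. Appl. Math. 49 (1970) 105--107.
\bibitem{RW} M. I. Reiman, R. J. Williams, A boundary property of semimartingale reflecting Brownian motions, Probab. Theory Related Fields 77 (1988) 87--97.
\bibitem{Ste} D. E. Stewart, Uniqueness for solutions of differential complementarity problems, Math. Program. 118 (2009) 327--345.
\bibitem{Wil} R. J. Williams, Semimartingale reflecting Brownian motions in the orthant, in: Stochastic Networks, IMA Vol. Math. Appl. 71, Springer, 1995, pp. 125--137.
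\end{thebibliography}

\end{document}
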